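\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\pO}{\partial\Omega}
\newcommand{\one}{\mathbf 1}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[The regularity problem for minimal graphs]{The $L^p$-regularity problem for the minimal surface equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the regularity problem for the minimal surface equation in bounded convex domains and in smooth bounded mean convex domains of $\R^n$. If the boundary datum lies in $W^{1,p}$, $2\le p<\infty$, then the non-tangential maximal function of $\sqrt{\log(1+|\nabla u|^2)}$ lies in $L^p$, and $\nabla u$ has finite non-tangential limits almost everywhere. The range of $p$ is optimal for $n\geq 3$: a continuous datum that belongs to $W^{1,p}$ for all $p<2$ can produce an infinite normal derivative on a set of positive measure. The square root of the logarithm is optimal for $n\ge4$, even for Lipschitz data.
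\end{abstract}

\maketitle

\noindent{\bf Keywords:} minimal surface equation, regularity problem, non-tangential maximal function, boundary gradient estimate, mean convex domains.

\medskip\noindent{\bf AMS classification:} 35J93 (primary), 35J67, 42B37, 53A10.

\tableofcontents

\section{Introduction}

The classical theory of the Dirichlet problem for the minimal surface equation
\begin{equation}\label{MSE}
\diver\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}=0
\end{equation}
rests on two gradient bounds. The interior one, due to Bombieri, De Giorgi and Miranda \cite{BDM}, controls $|\nabla u|$ at the center of a ball of radius $r$ by $C\exp(C\operatorname{osc}u/r)$. The boundary one, due to Jenkins and Serrin \cite{JS}, holds for $C^2$ data when the boundary has non-negative mean curvature. They also showed that this curvature condition is necessary if all smooth data are to admit a solution.

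The boundary bound comes from barriers, and it extends to $C^{1,\gamma}$ data; see \cite{Giu,Lie,Bou}. It is false for Lipschitz data. In that case the solution is only H\"older continuous \cite{Giu}, and Williams \cite{Wil86,Wil87} found the best exponent, which depends on the Lipschitz constant, as well as the best modulus of continuity for general continuous data. For Sobolev and $BV$ data, Meyer \cite{Mey} recently proved that the boundary values are attained in the sense of traces. These results on rough data concern $u$ rather than its gradient.

\smallskip

Harmonic functions with Lipschitz data can also have an unbounded gradient, but the linear theory has a substitute for the missing bound. It is known as the regularity problem, and it consists in estimating the non-tangential maximal function of $\nabla u$ by the $L^p$ norm of the tangential gradient of the datum. The problem was solved for the Laplacian in Lipschitz domains in \cite{JK,Ver} and in much rougher domains in \cite{MT}. For variable coefficients, we refer to \cite{KP93,DHP,MPT,Fen}. Non-tangential gradient bounds are also known for positive $p$-harmonic functions that vanish on a Lipschitz boundary \cite{LN}. In all these works, the ratio between the eigenvalues of the operator, or of its linearization, is bounded. For \eqref{MSE}, that ratio is $1+|\nabla u|^2$, which is the quantity to be estimated.

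The purpose of this article is to solve the regularity problem for \eqref{MSE}. As far as we know, when $n\ge3$ it was not known whether the gradient is non-tangentially bounded at almost every point, even for Lipschitz data on a ball. We prove a quantitative bound for all data in $W^{1,2}$, and we show that the exponent $2$ cannot be lowered.

\subsection{Precise statements}

\begin{definition}
A bounded domain $\Omega\subset\R^n$, $n\geq 2$, is called admissible if it is convex, or if its boundary is of class $C^{2,\gamma}$ for some $\gamma\in(0,1)$ and has non-negative mean curvature.
\end{definition}

Let $\sigma$ be the surface measure on $\pO$. If $f$ is defined on $\pO$, then $\nabla f$ stands for its tangential gradient. Given an aperture $\alpha>1$ and a point $x\in\pO$, set
\[\Gamma(x):=\{X\in\Omega,\ |X-x|<\alpha\dist(X,\pO)\},\qquad \cN(v)(x):=\sup_{\Gamma(x)}|v|.\]

\begin{theorem}\label{mainTh}
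Let $\Omega$ be admissible and $f\in W^{1,2}(\pO)$. There is a unique solution $u\in C^\infty(\Omega)\cap W^{1,1}(\Omega)$ to \eqref{MSE} with trace $f$, and it has the following properties.
\begin{enumerate}[(a)]
\item For $2\le p<\infty$, there exists $C=C(\Omega,\alpha,p)$ such that
\begin{equation}\label{Rp}
\Big\|\cN\Big(\sqrt{\log(1+|\nabla u|^2)}\Big)\Big\|_{L^p(\pO)}\le C\big(1+\|\nabla f\|_{L^p(\pO)}\big).
\end{equation}
\item There exist $c,C>0$, depending only on $\Omega$ and $\alpha$, such that $\|\nabla f\|_\infty\le L$ implies
\begin{equation}\label{Rinf}
\int_{\pO}\cN(\nabla u)^{c/(1+L^2)}\,d\sigma\le C.
\end{equation}
\item $\nabla u$ has a finite non-tangential limit at almost every point of $\pO$.
\end{enumerate}
\end{theorem}

In geometric terms, (c) says that the graph of $u$ meets the cylinder $\pO\times\R$ transversally above almost every point of $\pO$. Our second theorem shows how little room there is for improvement. We write
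\[\ell(R):=1\ \text{ if } n\ge4,\qquad \ell(R):=\log R\ \text{ if } n=3.\]

\begin{theorem}\label{sharpTh}
Let $n\ge3$, and let $\Omega$ be a smooth bounded convex domain such that $\{x\in\R^{n-1},\,|x|<2\}\times(0,1)\subset\Omega\subset\R^{n-1}\times(0,\infty)$.
\begin{enumerate}[(a)]
\item There is a continuous $f$, which belongs to $W^{1,p}(\pO)$ for all $p<2$, whose solution $u\in C^\infty(\Omega)\cap C^0(\overline\Omega)$ has an infinite normal derivative on a set of positive measure. In particular, $\cN(\nabla u)=\infty$ on that set.
\item There is $c=c(n)>0$ such that, for all large $L$, some $f$ with $\|\nabla f\|_\infty\le L$ gives a solution that satisfies
\[\sigma\big(\big\{\cN(\nabla u)\ge \exp(cL^2/\ell(L))\big\}\big)\ge c.\]
\end{enumerate}
\end{theorem}

We add three remarks.
\begin{enumerate}
\item When $n\ge4$, the function $\sqrt{\log}$ in \eqref{Rp} cannot be replaced by an increasing function of faster growth, for any $p$, and the exponent in \eqref{Rinf} has the right order as $L\to\infty$. The typical size of the gradient at the boundary can thus be exponential in the square of the Lipschitz constant, whereas the interior bound of \cite{BDM} is exponential in the first power of the oscillation.
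\item When $n=3$, the range $p\geq 2$ and the power $1/2$ of the logarithm are optimal, but a factor $\log L$ separates \eqref{Rinf} from our example. When $n=2$, we make no claim of optimality.
\item No smoothness is required of convex domains. If $B(0,r)\subset\Omega\subset B(0,R)$ and $\Omega$ is convex, the constants depend on $\Omega$ only through $n$, $r$ and $R$.
\end{enumerate}

The proof of Theorem \ref{mainTh} treats each band $\{|\nabla u|\approx e^j\}$ separately, using boxes whose width is $e^j$ times their height. To each band we attach a measure $\nu_j$ on $\pO$, and a weighted form of Reilly's identity \cite{Rei} bounds the sum of their masses. We then show that, in the cone $\Gamma(x)$, the logarithm of the gradient is controlled by the number of $j$ for which the maximal function of $\nu_j$ is not small at $x$. The main local estimate, Proposition \ref{propLocal}, uses an integration by parts in the transversal variable that turns a first order term into a square function. This device comes from the linear theory, see \cite{KP01} and, for the regularity problem, \cite{Fen}.

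\medskip

Section \ref{S2} contains the integral estimates, an interior estimate, and the barrier needed for the examples. Both theorems are proved in Section \ref{S3}. The notation $a\lesssim b$ stands for $a\le Cb$, with a constant whose dependence is specified in the text, and $a\approx b$ stands for $a\lesssim b\lesssim a$.

\section{Preliminaries}\label{S2}

\subsection{Coordinates near the boundary}\label{SScoord}

In Subsections \ref{SScoord}--\ref{SSlocal}, $\Omega$ is an admissible domain of class $C^{2,\gamma}$ and $f\in C^{2,\gamma}(\pO)$. By \cite{JS} (see \cite[Theorem 14.14]{GT}), there is a solution $u\in C^{2,\gamma}(\overline\Omega)\cap C^\infty(\Omega)$ to \eqref{MSE} with $u=f$ on $\pO$. The first proposition is the computation behind the barriers of \cite{JS}.

\begin{proposition}\label{propCollar}
There exist a compact neighborhood $\cC$ of $\pO$ in $\overline\Omega$ and a bi-Lipschitz $C^1$ diffeomorphism $(\pi,t):\cC\to\pO\times[0,1]$ such that $(\pi,t)(x)=(x,0)$ on $\pO$, the fibers $\pi^{-1}(x)$ are segments, $t\in C^2(\cC)$, and
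\begin{equation}\label{super}
\big[(1+|\xi|^2)I-\xi\otimes\xi\big]:\nabla^2t\le0\qquad\text{for all }\xi\in\R^n.
\end{equation}
\end{proposition}

\begin{proof}
If $\Omega$ is convex and contains $0$, let $\rho$ be its gauge function, and take $\cC:=\{1/2\le\rho\le1\}$, $\pi(X):=X/\rho(X)$ and $t:=2(1-\rho)$. Then \eqref{super} holds because $t$ is concave.

Otherwise, let $\delta$ be the distance to $\pO$ and $\pi$ the nearest point projection. For small $\delta_0$, the function $\delta$ is $C^2$ on $\cC:=\{X\in\overline\Omega,\ \delta\le\delta_0\}$, and $\Delta\delta\le0$ there \cite[Section 14.6]{GT}. Take $\mu>\sup_{\cC}|\nabla^2\delta|$ and $t:=(1-e^{-\mu\delta})/(1-e^{-\mu\delta_0})$. If $\xi_\top$ is the component of $\xi$ orthogonal to $\nabla\delta$, the left-hand side of \eqref{super} is a positive multiple of
\[(1+|\xi|^2)\Delta\delta-\nabla^2\delta\,\xi_\top\cdot\xi_\top-\mu(1+|\xi_\top|^2)\le0.\qedhere\]
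\end{proof}

Note that $t\approx\dist(\cdot,\pO)$ and $|\nabla t|\approx1$. Sets defined by conditions on $\pi$ and $t$ are understood to be subsets of $\cC$, and $\nabla_\top$ is the component of the gradient tangent to the level sets of $t$.

Write $\Delta(x,r):=B(x,r)\cap\pO$, where any $r>0$ is allowed. The measure $\sigma$ is Ahlfors regular, hence doubling. Since $\pO$ is connected,\footnote{A bounded component of $\R^n\setminus\overline\Omega$ would give a point of negative mean curvature, namely the point of its closure that is farthest from the origin.} there is $\kappa\ge1$ such that
\begin{equation}\label{Poincare}
\fint_{\Delta(x,r)}\Big|g-\fint_{\Delta(x,r)}g\Big|\,d\sigma\lesssim r\fint_{\Delta(x,\kappa r)}|\nabla g|\,d\sigma .
\end{equation}
In Subsections \ref{SScoord}--\ref{SSlocal} and \ref{SSsmooth}, constants depend on $\Omega$ only through $n$, $\diam\Omega$, the bi-Lipschitz constant of $(\pi,t)$, and the Ahlfors and Poincar\'e constants of $\pO$. If $\Omega$ is convex and $B(0,r)\subset\Omega\subset B(0,R)$, all of these are controlled by $n,r,R$, since the radial projection of $\pO$ onto the sphere is bi-Lipschitz.

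We shall use the notation
\begin{gather*}
W:=\sqrt{1+|\nabla u|^2},\qquad w:=\log W,\qquad A:=W^2I-\nabla u\otimes\nabla u,\\
Q:=|\nabla^2u|^2-(\Delta u)^2,\qquad P:=A\nabla t\cdot\nabla t,\qquad G:=1+|\nabla f|^2.
\end{gather*}
We have $P=|\nabla t|^2(1+|\nabla_\top u|^2)\gtrsim1$ in $\cC$, and $P\approx G$ on $\pO$. Let $\bar f$ be the mean of $f$. The function $u$ minimizes area, so we may compare it with the function equal to $\bar f+(1-t)(f\circ\pi-\bar f)$ in $\cC$ and to $\bar f$ elsewhere. By \eqref{Poincare}, this gives
\begin{equation}\label{area}
\int_\Omega W\,dX\lesssim1+\|\nabla f\|_{L^1(\pO)}.
\end{equation}

\subsection{A square function estimate}

Equation \eqref{MSE} reads $\Delta u=\nabla u\cdot\nabla w$, and $W^2\nabla w=\nabla^2u\,\nabla u$. It follows that $\diver A$ and $A\nabla w$ are both equal to $\nabla^2u\,\nabla u-\Delta u\,\nabla u$, a field whose divergence is $Q$. Therefore, for every smooth function $\Phi$,
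\begin{equation}\label{ident}
\diver[\Phi(w)A]=(\Phi+\Phi')(w)\,A\nabla w,\qquad \diver[A\nabla w]=Q.
\end{equation}
The eigenvalues of $A$ are $1,W^2,\dots,W^2$. Hence
\begin{equation}\label{ineq1}
|\nabla w|^2\le A\nabla w\cdot\nabla w=W^{-2}|\nabla^2u\,\nabla u|^2-(\Delta u)^2\le Q.
\end{equation}
Moreover, the Gram determinant of two vectors with respect to $A$ is at least $W^2$ times their Euclidean Gram determinant. For $\nabla w$ and $\nabla t$, we obtain $W^2|\nabla_\top w|^2|\nabla t|^2\le P\,A\nabla w\cdot\nabla w$, and so
\begin{equation}\label{ineq2}
W|\nabla_\top w|\lesssim\sqrt{PQ}\qquad\text{in }\cC.
\end{equation}

For $j\in\mathbb N$, let $S_j:=\{X\in\overline\Omega,\ |w(X)-j|<2\}$, and define a measure on $\pO$ by
\[\nu_j(E):=\int_{E\cap S_j}G\,d\sigma+\int_{S_j\cap\{\pi\in E,\ t<1/2\}}t\,Q\,dX.\]

\begin{proposition}\label{propGlobal}
For every $k\in\mathbb N$,
\[\sum_{j\ge k}\nu_j(\pO)\lesssim\int_{\pO\cap\{w>k-3\}}G\,d\sigma.\]
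\end{proposition}

\begin{proof}
Let $\Psi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,k-3]$ and to $1$ on $[k-2,\infty)$. The function $\Phi(s):=\int_{-\infty}^se^{\tau-s}\Psi(\tau)\,d\tau$ satisfies $\Phi+\Phi'=\Psi$ and $0\le\Phi\le\one_{(k-3,\infty)}$. By \eqref{ident},
\[\diver\diver[\Phi(w)A]=\Psi(w)Q+\Psi'(w)A\nabla w\cdot\nabla w\ge\Psi(w)Q\geq 0.\]
Let $h$ be smooth, concave and non-decreasing, with $h(s)=s$ for $s\le1/2$ and $h$ constant for $s\geq3/4$. Extend $\varphi:=h(t)$ by a constant to $\overline\Omega$. By \eqref{super}, $A:\nabla^2\varphi=h'A:\nabla^2t+h''P\le0$. Since $\varphi$ vanishes on $\pO$, two integrations by parts give
\[\int_\Omega\varphi\,\Psi(w)Q\,dX\le\int_\Omega\Phi(w)A:\nabla^2\varphi\,dX+\int_{\pO}\Phi(w)\frac{P}{|\nabla t|}\,d\sigma\lesssim\int_{\pO\cap\{w>k-3\}}G\,d\sigma.\]
To conclude, note that the sets $S_j$, $j\ge k$, are contained in $\{w>k-2\}$, and that each point belongs to at most four of them.
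\end{proof}

\subsection{Tangential derivatives in a band}\label{SSlocal}

In order to use \eqref{ineq2}, we need a local bound on $P$.

\begin{proposition}\label{propLocal}
For $j\in\mathbb N$, $x\in\pO$, $r>0$ and $0<T\le1/2$,
\[\frac1T\int_{\{\pi\in\Delta(x,r),\ t<T,\ |w-j|\le1\}}P\,dX\lesssim\nu_j(\Delta(x,2r))+\Big(\frac{e^jT}{r}\Big)^2\sigma(\Delta(x,r)).\]
\end{proposition}

\begin{proof}
Write $\langle g\rangle_s:=\int_{\{t=s\}}g\,|\nabla t|^{-1}d\cH^{n-1}$. The coarea formula and the divergence theorem give
\[\int_0^T\langle g\rangle_s\,ds=\int_{\{t<T\}}g\,dX,\qquad\frac d{ds}\langle \mathbf V\cdot\nabla t\rangle_s=\langle\diver \mathbf V\rangle_s .\]
Let $\eta:=\eta_0\circ\pi$, where $\eta_0\in C_0^\infty(B(x,2r))$ is a cut-off function equal to $1$ on $B(x,r)$, so that $|\nabla\eta|\lesssim1/r$. Fix $\zeta\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set $\chi(s):=\zeta(s-j)^2$ and $\psi:=\chi+\chi'$. Then $|\psi|\lesssim\sqrt\chi$ and $|\psi'|\lesssim1$. Below, $\chi$ and $\psi$ are evaluated at $w$. Define
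\begin{gather*}
Y(s):=\langle\eta^2\chi P\rangle_s,\qquad Z(s):=\langle\eta^2\psi A\nabla w\cdot\nabla t\rangle_s,\\
q(s):=\langle Q\,\one_{S_j\cap\{\pi\in\Delta(x,2r)\}}\rangle_s,
\end{gather*}
and put $\nu:=\nu_j(\Delta(x,2r))$ and $b:=e^jr^{-1}\sigma(\Delta(x,r))^{1/2}$. By the definition of $\nu_j$, and because $A\le e^{2j+4}I$ on $S_j$,
\[Y(0)+\int_0^{1/2}s\,q(s)\,ds\lesssim\nu,\qquad\langle\one_{S_j}A\nabla\eta\cdot\nabla\eta\rangle_s\lesssim b^2.\]

From \eqref{ident}, we have
\begin{align*}
\diver[\eta^2\chi A\nabla t]&=\eta^2\psi A\nabla w\cdot\nabla t+2\eta\chi A\nabla\eta\cdot\nabla t+\eta^2\chi A:\nabla^2t,\\
\diver[\eta^2\psi A\nabla w]&=\eta^2\psi Q+\eta^2\psi'A\nabla w\cdot\nabla w+2\eta\psi A\nabla\eta\cdot\nabla w.
\end{align*}
We discard the last term of the first line by \eqref{super}, and we use \eqref{ineq1} and the Cauchy--Schwarz inequality for the form $A$. The result is
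\[Y'\le Z+Cb\sqrt Y,\qquad|Z|\lesssim\sqrt{Yq},\qquad|Z'|\lesssim q+b^2.\]
Only $s\,q(s)$ has a controlled integral, so the second bound does not suffice to integrate $Z$. We integrate by parts in the transversal variable instead:
\[\int_0^sZ(\tau)\,d\tau=sZ(s)-\int_0^s\tau Z'(\tau)\,d\tau\le\tfrac12Y(s)+C\big(s^2q(s)+\nu+b^2s^2\big).\]
Consequently, for $s\le T$,
\[Y(s)\lesssim\nu+s^2q(s)+b^2T^2+b\int_0^T\sqrt{Y(\tau)}\,d\tau.\]
The mean $\bar Y$ of $Y$ on $(0,T)$ thus satisfies $\bar Y\lesssim\nu+b^2T^2+bT\sqrt{\bar Y}$. Hence $\bar Y\lesssim\nu+b^2T^2$, which proves the proposition.
\end{proof}

\subsection{An interior estimate}

The next result allows us to pass from averages of $w$ to its pointwise values.

\begin{proposition}\label{propInt}
There is $C_0=C_0(n)$ with the following property. Let $u$ solve \eqref{MSE} in $B=B(X,r)$, and let $\theta$ be a Lipschitz function on $B$ that equals $1$ on $\{w\ge w(X)-C_0\}$. Then
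\[\Big|1-\fint_B\theta\Big|\le C(n)\,r\fint_B|\nabla\theta|.\]
\end{proposition}

\begin{proof}
The graph $M$ of $u$ is an area-minimizing boundary in $B\times\R$. Its area in a ball of radius $s$ contained in $B\times\R$ is at most $Cs^n$, and at least $cs^n$ if the ball is centered on $M$. The function $1/W$ is positive and superharmonic on $M$. Let $M_s$ be the part of $M$ within distance $s$ of $(X,u(X))$. The weak Harnack inequality of Bombieri and Giusti \cite[Theorem 6]{BG} states that, for some $\beta=\beta(n)\le1/2$, every positive superharmonic function $v$ on $M_r$ satisfies $\fint_{M_{\beta r}}v\le C\inf_{M_{\beta r}}v$. With $v=1/W$, we find that $w\ge w(X)-C_0$ on a subset $M'$ of $M_{\beta r}$ that carries at least half of its area.

Let $\mu$ be the image of $\cH^n|_{M'}$ under the projection onto $\R^n$. It is supported in $\overline B(X,r/2)$, its mass is comparable to $r^n$, and $\theta=1$ holds $\mu$-almost everywhere. Moreover, $\mu(B(Y,s))\lesssim rs^{n-1}$ for every ball. This is clear if $s\geq r/10$. Otherwise, we cover the part of $M'$ above $B(Y,s)$ by $Cr/s$ balls of radius $2s$. By \cite{MZ}, this growth condition implies $\int|g|\,d\mu\lesssim r\int|\nabla g|$ for all compactly supported Lipschitz functions $g$. We apply this inequality to $\theta-\fint_B\theta$ times a cut-off function, and we finish with the Poincar\'e inequality in $B$.
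\end{proof}

\subsection{A barrier}

In this subsection, $d:=n-1\ge2$, points of $\R^n$ are written $(x,t)\in\R^d\times\R$, and constants depend only on $n$. We show that a sparse array of spikes in the datum doubles the slope of a steep solution. As in the homogenization of perforated domains \cite{CM}, the spikes act through their capacity.

\begin{proposition}\label{propBarrier}
There is $N_0=N_0(n)\geq 1$ such that, for every $R\ge4$, we can find $\varrho(R)>0$ and a function $g_R:\R^d\to[0,3]$ with the following properties.
\begin{enumerate}[(i)]
\item $g_R$ is $R$-Lipschitz and $a\Z^d$-periodic for some $a\le1$, and $\{g_R>0\}$ fills a proportion at most $C\ell(R)R^{-2}$ of a period cell.
\item Let $K\ge R^{N_0}$. Let $u$ solve \eqref{MSE} in $B(x_0,\varrho(R))\times(0,1)$ and be continuous on the closure of this cylinder. If $u\ge Kt$ and $u(\cdot,0)\ge g_R$, then $u(x_0,t)\ge2Kt$ for $0\le t\le1/(4K)$.
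\end{enumerate}
\end{proposition}

\begin{proof}
Define $a$ by $a^d=c_0R^{2-d}/\ell(R)$, where $c_0\in(0,1)$ is a small dimensional constant, and set
\[g_R(x):=\min\big\{3,\ \big(4-R\dist(x,a\Z^d)\big)_+\big\}.\]
Property (i) is clear. For (ii), we denote the vertical variable by $z$, and we construct a barrier of the form $Kt=F(x,z)$.

Let $\Sigma:=a\Z^d\times[1,2]$, let $D(x,z)$ be the distance to $\Sigma$, and let $V\geq 0$ be the Green potential of $a^d\cH^1|_\Sigma$ in the half-space $\{z>0\}\subset\R^{d+1}$. An expansion in Fourier series in $x$ gives
\[V(x,z)=V_0(z)+a\int_1^2\Big[H\Big(\frac xa,\frac{z-s}a\Big)-H\Big(\frac xa,\frac{z+s}a\Big)\Big]ds,\]
where
\[V_0(z):=\int_1^2\min(z,s)\,ds,\qquad H(x,z):=\sum_{\xi\in2\pi\Z^d\setminus\{0\}}\frac{e^{i\xi\cdot x-|\xi||z|}}{2|\xi|}.\]
The function $H-|z|/2$ is a periodic fundamental solution of $-\Delta$, and $H$ decays like $e^{-2\pi|z|}$. Therefore $|H|\lesssim e^{-|z|}\dist(\cdot,\Z^d\times\{0\})^{1-d}$. If $z\ge0$ and $D\ge1/R$, we deduce that
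\[|V-V_0|\lesssim a^2\int_\R e^{-|s|}\Big(\frac Da+|s|\Big)^{1-d}ds\lesssim a^dR^{d-2}\ell(R)=c_0.\]
The odd extension of $V-V_0$ is harmonic in $\{|z|<1\}$, so its first and second derivatives are $O(c_0)$ in $\{|z|\le1/2\}$. We fix $c_0$ so that $|V-V_0|\le z/100$ whenever $z\geq 0$ and $D\ge1/R$.

For $0\le z\le3$, let
\[F(x,z):=2z-\tfrac74V(x,z)-\tfrac1{100}z^2.\]
We have $\Delta F=-1/50$ outside $\Sigma$. Since $V_0(z)\le z$, with equality for $z\le1$, and $V_0(3)=3/2$,
\begin{equation}\label{propF}
F\ge\frac z5\ \text{ if }D\ge\frac1R,\qquad F\le\frac z2\ \text{ if }z\le\frac12,\qquad F(x,3)>3.
\end{equation}
If $D\le1/4$, the nearest segment of $\Sigma$ alone gives $V\gtrsim a^d\int_0^{1/2}(D+s)^{1-d}ds$. So $F$ is continuous with values in $[-\infty,\infty)$. On $\{F\ge0\}$ we have $V\le4$, and the same lower bound forces $D\ge R^{-C}$. Interior estimates for positive harmonic functions when $z\ge1/2$, and the bounds above when $z\le1/2$, yield
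\[|\nabla F|+|\nabla^2F|\le R^{C}\qquad\text{on }\{F\ge0\}.\]

To localize, set $\tilde z:=z+\mu|x-x_0|^2$ and $\tilde F(x,z):=F(x,\tilde z)$, where $\mu\in(0,1)$. Consider the points where $0\le\tilde z\le3$, $\tilde F\ge0$ and $\mu|x-x_0|^2\le3$. There, the first and second derivatives of $\tilde F$ differ from those of $F$ at $(x,\tilde z)$ by $O(R^C\sqrt\mu)$. We can thus choose $\mu=\mu(R)$ and $N_0=N_0(n)$ so that, at these points and for $K\ge R^{N_0}$,
\begin{equation}\label{strict}
\Delta\tilde F-\frac{\nabla^2\tilde F\,\nabla\tilde F\cdot\nabla\tilde F}{K^2+|\nabla\tilde F|^2}<0.
\end{equation}

Take $\varrho(R):=2/\sqrt\mu$. We claim that $z\le u(x,t)$ on the compact set
\[\mathcal R:=\{(x,t,z),\ |x-x_0|\le\varrho(R),\ 0\le t\le1,\ 0\le\tilde z\le3,\ \tilde F(x,z)\le Kt\}.\]
If not, $z-u$ has a positive maximum on $\mathcal R$, at a point where
\[0\le Kt\le u<z\le\tilde z\le3.\]
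Hence $\mu|x-x_0|^2<3$, $t<1$ and $\tilde z>0$. We also have $\tilde z<3$, since $F(x,3)>3$. Finally $t>0$, for otherwise $F(x,\tilde z)\le0$, so $D(x,\tilde z)<1/R$ by \eqref{propF}, and $u(x,0)\ge g_R(x)=3$.

Only the constraint $\tilde F-Kt\le0$ can therefore be active, and it is active because $z-u$ has no critical point. There is then $\lambda>0$ such that $\nabla(z-u)=\lambda\nabla(\tilde F-Kt)$ and $\nabla^2(z-u)\le\lambda\nabla^2(\tilde F-Kt)$ on the hyperplane orthogonal to this gradient. On that hyperplane, the trace of the left-hand side vanishes by \eqref{MSE}, while the trace of the right-hand side is negative by \eqref{strict}. This contradiction proves the claim.

If $Kt\le1/4$, then $(x_0,t,2Kt)\in\mathcal R$ by \eqref{propF}, and (ii) follows.
\end{proof}

\section{Proof of the main theorems}\label{S3}

\subsection{Case of smooth data}\label{SSsmooth}

\begin{theorem}\label{aprioriTh}
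Let $\Omega$, $f$ and $u$ be as in Subsection \ref{SScoord}. For $1\le q<\infty$,
\[\|\cN(w)\|_{L^q(\pO)}\lesssim\|G\|_{L^q(\pO)}.\]
If $\|\nabla f\|_\infty\le L$, then $\int_{\pO}\exp\big(c\,\cN(w)/(1+L^2)\big)\,d\sigma\lesssim1$. The constants depend only on $\alpha$, on $q$ in the first bound, and on the parameters of $\Omega$ listed after \eqref{Poincare}.
\end{theorem}

\begin{proof}
By increasing $\alpha$, we may assume that every cone $\Gamma(x)$ contains $\{t=1/4\}$. Let $\epsilon\in(0,1/2)$ be a small constant, depending only on $\alpha$ and the parameters of $\Omega$. We call $j\in\mathbb N$ \emph{good for $x\in\pO$} if
\[\nu_j(\Delta(x,r))\le\epsilon^2\sigma(\Delta(x,r))\qquad\text{for all }r>0,\]
and \emph{bad for $x$} otherwise. Let $j_0$ be the least integer with $e^{j_0}\ge C_1(1+\|\nabla f\|_{L^1})$, where $C_1>2+\diam\Omega$ is fixed in Step 2. Let $J(x)$ be the number of $j\ge j_0$ that are bad for $x$. Since $w$ is bounded, $\nu_j=0$ for large $j$, and so $J$ is a bounded function.

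In the first three steps, $x$ is fixed. For $r>0$ and $0<T\le1/2$, we write
\begin{gather*}
U(r,T):=\{\pi\in\Delta(x,r),\ T/4<t<T\},\qquad E_j:=\{j<w<j+1\},\\
\theta_j:=\min\{(w-j)_+,1\},\qquad m_j(r,T):=\fint_{U(r,T)}\theta_j .
\end{gather*}
Observe that $|U(r,T)|\approx T\sigma(\Delta(x,r))$ and $\nabla\theta_j=\one_{E_j}\nabla w$.

\smallskip\noindent{\bf Step 1: Small oscillation at good levels.} Let $j$ be good for $x$, and let $r\le e^jT/\epsilon$. The definition of $\nu_j$ and Proposition \ref{propLocal} give
\begin{equation}\label{avQP}
\fint_{U(\kappa r,T)}Q\one_{E_j}\lesssim\frac{\epsilon^2}{T^2},\qquad\fint_{U(\kappa r,T)}P\one_{E_j}\lesssim\epsilon^2+\Big(\frac{e^jT}r\Big)^2\lesssim\Big(\frac{e^jT}r\Big)^2.
\end{equation}
We apply the Poincar\'e inequality in each of the variables $\pi$ and $t$, and then \eqref{ineq1}, \eqref{ineq2} and \eqref{avQP}. Since $W\geq e^j$ on $E_j$,
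\begin{multline}\label{osc}
\fint_{U(r,T)}|\theta_j-m_j(r,T)|\lesssim\fint_{U(\kappa r,T)}\big(r|\nabla_\top\theta_j|+T|\nabla\theta_j|\big)\\
\lesssim\fint_{U(\kappa r,T)}\big(re^{-j}\sqrt{PQ}+T\sqrt Q\big)\one_{E_j}\lesssim\epsilon.
\end{multline}
In particular, if two such regions overlap in a fixed proportion of each, the corresponding averages of $\theta_j$ differ by $O(\epsilon)$.

\smallskip\noindent{\bf Step 2: Wide regions.} We claim that if $j\ge j_0$ is good for $x$, then
\begin{equation}\label{wide}
m(T):=m_j(e^jT/\epsilon,T)\le1/4\qquad\text{for }0<T\le1/2.
\end{equation}
We have $\theta_j(1-\theta_j)\le\one_{E_j}\lesssim P\one_{E_j}$. So \eqref{avQP} and \eqref{osc}, with $r=e^jT/\epsilon$, give $m(T)(1-m(T))\lesssim\epsilon$. If $\epsilon$ is small, $m$ takes no value in $(1/4,3/4)$. By Step 1, we also have $|m(T)-m(T')|<1/2$ for $T/2\le T'\le T$. It thus suffices to check \eqref{wide} for $T=1/2$. In that case the region is $\{1/8<t<1/2\}$, and \eqref{area} yields
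\[m(1/2)\lesssim e^{-j}\int_\Omega W\,dX\lesssim1/C_1.\]
The claim follows if $C_1$ is large enough.

Let $T\to0$ in \eqref{wide}. As $w$ is continuous on $\overline\Omega$, we get $w(x)<j+1$. The least good $j\ge j_0$ is at most $j_0+J(x)$, and so
\begin{equation}\label{wbdry}
w(x)<j_0+J(x)+1.
\end{equation}

\smallskip\noindent{\bf Step 3: The non-tangential bound.} We now prove that
\begin{equation}\label{Nw}
\cN(w)(x)\lesssim j_0+J(x).
\end{equation}
Since $\diver[A\nabla w]\ge0$, the maximum of $w$ on $\Omega\setminus\{t<1/4\}$ is attained on $\{t=1/4\}$. So it is enough to bound $w(X)$ for $X\in\Gamma(x)$ with $t(X)\le1/4$.

Put $T:=2t(X)$. There are $c>0$ and $C_\alpha\geq1$ such that $B_X:=B(X,cT)$ is contained in $U(C_\alpha T,T)$. We require $\epsilon\le1/C_\alpha$. Let $j$ be the least good integer with $j\geq j_0$, and set $r_k:=2^{-k}e^jT/\epsilon$. Let $k_*\geq0$ be the index for which $C_\alpha T\le r_{k_*}<2C_\alpha T$. Then $k_*\le\log_2(e^j/\epsilon)$.

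Take an integer $i$ that is good for $x$ and satisfies $j\le i\le w(X)-C_0-1$. Step 1 applies to $\theta_i$ on all the regions $U(r_k,T)$. On the widest one, \eqref{wide} gives
\[m_i(r_0,T)\le m_j(r_0,T)\le1/4.\]
The region $U(r_{k_*},T)$ contains $B_X$ and has comparable measure. By Proposition \ref{propInt} and the gradient bound in \eqref{osc}, we have $1-\fint_{B_X}\theta_i\lesssim\epsilon$. Another use of \eqref{osc} shows that $m_i(r_{k_*},T)\ge3/4$ if $\epsilon$ is small. Consecutive terms of the sequence $m_i(r_k,T)$ differ by $O(\epsilon)$, so there is $k(i)\in\{0,\dots,k_*\}$ such that
\[1/4\le m_i(r_{k(i)},T)\le3/4.\]
Outside $E_i$, the function $\theta_i$ equals $0$ or $1$, and hence differs from this average by at least $1/4$. By \eqref{osc}, and for small $\epsilon$, the set $E_i$ fills more than half of $U(r_{k(i)},T)$. This is our last condition on $\epsilon$.

The sets $E_i$ are disjoint, so the map $i\mapsto k(i)$ is injective. The interval $[j,w(X)-C_0-1]$ therefore contains at most $k_*+1$ good integers. It contains at most $J(x)$ bad ones. Hence
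\[w(X)\le j+C_0+k_*+2+J(x)\lesssim j_0+J(x),\]
which is \eqref{Nw}.

\smallskip\noindent{\bf Step 4: Counting the bad levels.} For an integer $k\ge0$, $(J(x)-k)_+$ is at most the number of $j\ge j_0+k$ that are bad for $x$. The weak type $(1,1)$ of the Hardy--Littlewood maximal operator, Proposition \ref{propGlobal} and \eqref{wbdry} give
\begin{equation}\label{Garsia}
\int_{\pO}(J-k)_+\,d\sigma\lesssim\sum_{j\ge j_0+k}\nu_j(\pO)\lesssim\int_{\{w>j_0+k-3\}}G\,d\sigma\le\int_{\{J\ge k-3\}}G\,d\sigma.
\end{equation}
We conclude as in Garsia's lemma from martingale theory \cite{Gar}. The case $k=0$ says that $\|J\|_1\lesssim\|G\|_1$. If $q>1$, we multiply \eqref{Garsia} by $(k+1)^{q-2}$ and sum over $k$. As $G\ge1$, we obtain
\[\int_{\pO}(J+4)^q\,d\sigma\lesssim\int_{\pO}(J+4)^{q-1}G\,d\sigma.\]
Since $J$ is bounded, H\"older's inequality gives $\|J\|_q\lesssim\|G\|_q$. We also have $j_0\lesssim1+\log(1+\|\nabla f\|_{L^1})\lesssim\|G\|_q$, so the first bound of the theorem follows from \eqref{Nw}.

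Now assume that $G\le1+L^2$, and let $s\in(0,1]$. We have
\[\sum_{k\ge0}e^{sk}(J-k)_+\gtrsim s^{-2}e^{sJ}\ \text{ if }J\ge1/s,\qquad\sum_{k=0}^{J+3}e^{sk}\lesssim s^{-1}e^{sJ}.\]
Multiplying \eqref{Garsia} by $e^{sk}$ and summing, we find
\[\int_{\pO}e^{sJ}d\sigma\le e\,\sigma(\pO)+Cs(1+L^2)\int_{\pO}e^{sJ}d\sigma.\]
For $s=c/(1+L^2)$ with $c$ small, the last term is absorbed. Since $sj_0\lesssim1$, the second bound follows from \eqref{Nw} as well.
\end{proof}

\subsection{Case of Sobolev data}

\begin{proof}[Proof of Theorem \ref{mainTh}]
If $u$ and $v$ are two solutions in $W^{1,1}(\Omega)$ with the same trace, we may test both equations with $u-v\in W_0^{1,1}(\Omega)$, because the field in \eqref{MSE} is bounded. The map $\xi\mapsto\xi/\sqrt{1+|\xi|^2}$ is strictly monotone, so $u=v$.

\smallskip\noindent{\bf Existence and estimates.} If $\Omega$ is convex, we assume that $0\in\Omega$, and we choose smooth convex domains $\Omega_k$ whose gauges converge locally uniformly to that of $\Omega$. We let $x_k\in\pO_k$ be the point on the same ray as $x\in\pO$. The formulas of Proposition \ref{propCollar} still define a bi-Lipschitz map $(\pi,t)$ for $\Omega$. If $\Omega$ is not convex, we take $\Omega_k=\Omega$ and $x_k=x$. In both cases the parameters of $\Omega_k$ are uniformly controlled. We may assume that $\alpha$ is so large that the fibers of $\pi$, for $\Omega$ and for all the $\Omega_k$, lie in the cones of aperture $\alpha/2$.

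By mollifying $f-\bar f$, on the sphere or in charts, we obtain $f_k\in C^{2,\gamma}(\pO_k)$, bounded in $L^2$, such that $f_k(x_k)\to f(x)$ for almost every $x$ and $\|\nabla f_k\|_p\lesssim\|\nabla f\|_p$ for $2\le p\le\infty$. Let $u_k$ be the corresponding solutions. A compact subset of $\Omega$ lies in all the cones of some large aperture, so Theorem \ref{aprioriTh} shows that $\nabla u_k$ is locally uniformly bounded. On the fiber of $x_k$,
\begin{equation}\label{fiber}
|u_k(X)-f_k(x_k)|\le|X-x_k|\exp\big(\cN(w_k)(x_k)\big).
\end{equation}
For each $k$, we can choose a fiber on which $|f_k(x_k)|+\cN(w_k)(x_k)$ is bounded independently of $k$. Thus $u_k$ is locally uniformly bounded too. By interior regularity, a subsequence converges in $C^\infty_{loc}(\Omega)$ to a solution $u$, and $u\in W^{1,1}(\Omega)$ by \eqref{area}.

Along this subsequence, let $\Lambda(x):=\liminf\cN(w_k)(x_k)$. Then $\cN(w)\le\Lambda$. Fatou's lemma and Theorem \ref{aprioriTh}, with $q=p/2$, give \eqref{Rp} and \eqref{Rinf}, and show that $\Lambda$ is finite almost everywhere. By \eqref{fiber}, $|u(X)-f(x)|\le|X-x|e^{\Lambda(x)}$ on almost every fiber. Hence the trace of $u$ is $f$.

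\smallskip\noindent{\bf Non-tangential limits.} The field $\nabla u/W$ is bounded and divergence free, so it has a normal trace $g\in L^\infty(\pO)$:
\begin{equation}\label{flux}
\int_\Omega\frac{\nabla u}W\cdot\nabla\varphi\,dX=-\int_{\pO}g\varphi\,d\sigma\qquad\text{for }\varphi\in C_0^\infty(\R^n).
\end{equation}
Let $F_K$ be the set of $y\in\pO$ such that $\cN(\nabla u)(y)\le K$ and $u\to f(y)$ along $\pi^{-1}(y)$. The sets $F_K$, $K\in\mathbb N$, cover almost all of $\pO$. Almost every $x\in F_K$ is a density point of $F_K$, a Lebesgue point of $g$ and of the unit normal, a point where $\pO$ has a tangent plane, and a point of approximate differentiability of $f$. Fix such a point. We may assume that $x=0$, that $f(0)=0$, and that $\Omega/r$ converges to $\R^n_+=\{X_n>0\}$ as $r\to0$. Put $\xi:=\nabla f(0)$ and $u_r(X):=u(rX)/r$.

Let $X$ range over a compact subset of $\R^n_+$. By density, $rX$ is within distance $o(r)$ of a fiber $\pi^{-1}(y)$ with $y\in F_K$ and $f(y)=\xi\cdot y+o(r)$. Therefore, for small $r$,
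\[|\nabla u_r(X)|\le K,\qquad|u_r(X)-\xi\cdot X|\le C(K+|\xi|)X_n+o(1).\]
Every sequence $r\to0$ thus has a subsequence along which $u_r$ converges in $C^\infty_{loc}(\R^n_+)$ to a $K$-Lipschitz solution $v$ with $v=\xi\cdot X$ on $\partial\R^n_+$.

For $h\in\partial\R^n_+$, the function $v(\cdot+h)-v-\xi\cdot h$ is bounded, vanishes on $\partial\R^n_+$, and solves a uniformly elliptic linear equation in divergence form. The boundary H\"older estimate on large half-balls shows that it is zero. So $v-\xi\cdot X$ depends only on $X_n$, and \eqref{MSE} gives $v=\xi\cdot X+\lambda X_n$ for some $\lambda\in\R$. We rescale \eqref{flux} and pass to the limit, to find
\[\frac\lambda{\sqrt{1+|\xi|^2+\lambda^2}}=g(0).\]
Hence $\lambda$ does not depend on the subsequence, and $\nabla u_r\to\xi+\lambda e_n$ locally uniformly in $\R^n_+$. This proves (c).
\end{proof}

\subsection{The examples}

\begin{proof}[Proof of Theorem \ref{sharpTh}]
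We use the notation of Proposition \ref{propBarrier}. Let $K_0\ge4^{N_0}$ be a large dimensional constant, and set $K_i:=2^iK_0$. Suppose that $I\in\mathbb N\cup\{\infty\}$ and numbers $R_i\in[4,K_i^{1/N_0}]$, $0\le i<I$, are given. Put $\rho_i:=1+2^{-i-1}$ and $h_0:=1$. Choose $\lambda_i>0$ and $h_{i+1}$ inductively so that
\[\lambda_i\le\min\{h_i,2^{-i}/6\},\qquad\lambda_i\varrho(R_i)\le\rho_i-\rho_{i+1},\qquad h_{i+1}:=\lambda_i/(4K_i).\]
The function
\[f_i(x):=\min\{\lambda_ig_{R_i}(x/\lambda_i),\ (2-|x|)_+\}\]
is $R_i$-Lipschitz, equals $\lambda_ig_{R_i}(x/\lambda_i)$ for $|x|\le3/2$, and satisfies
\begin{equation}\label{supp}
|\{f_i>0\}|\lesssim\ell(R_i)R_i^{-2}.
\end{equation}
Define $f:=\sup_if_i$ on $\{|x|<2\}\times\{0\}$, and $f:=K_0t$ on the rest of $\pO$. Since $\|f_i\|_\infty\le2^{-i}$, the function $f$ is continuous. By \cite{JS}, it has a solution $u\in C^\infty(\Omega)\cap C^0(\overline\Omega)$.

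The comparison principle gives $u\ge K_0t$. We apply Proposition \ref{propBarrier} successively to the solutions $u(\lambda_i\,\cdot)/\lambda_i$, and we obtain, for every finite $i\le I$,
\begin{equation}\label{lower}
u(x,t)\ge K_it\qquad\text{for }|x|\le\rho_i,\ 0\le t\le h_i.
\end{equation}

For (a), take $I=\infty$ and $R_i=K_i^{1/N_0}$. By \eqref{supp},
\[\sum_i\|\nabla f_i\|_p^p\lesssim\sum_i\ell(R_i)R_i^{p-2}<\infty\qquad\text{for }1\le p<2,\]
so $f\in W^{1,p}(\pO)$ for these $p$. If $K_0$ is large, \eqref{supp} also shows that $f$ vanishes on at least half of the disc $\{|x|<1\}$. At these points, \eqref{lower} gives $(u(x,t)-f(x))/t\to+\infty$ as $t\to0$.

For (b), let $L\ge K_0$, and take $R_i=\min\{K_i^{1/N_0},L\}$ and $I=\lfloor c_1L^2/\ell(L)\rfloor$. Then $\|\nabla f\|_\infty\le L$, and
\[\sum_{i<I}\ell(R_i)R_i^{-2}\le\sum_{i\ge0}\ell(K_i^{1/N_0})K_i^{-2/N_0}+c_1.\]
If $K_0$ is large and $c_1$ is small, $f$ again vanishes on at least half of the disc. There, \eqref{lower} and the mean value theorem give $\cN(\nabla u)\ge K_I\ge2^{c_1L^2/\ell(L)}$.
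\end{proof}

\begin{thebibliography}{Wil87}

\bibitem[BDM]{BDM} E. Bombieri, E. De Giorgi, M. Miranda. Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche. \emph{Arch. Rational Mech. Anal.} 32 (1969), 255--267.

\bibitem[BG]{BG} E. Bombieri, E. Giusti. Harnack's inequality for elliptic differential equations on minimal surfaces. \emph{Invent. Math.} 15 (1972), 24--46.

\bibitem[Bou]{Bou} T. Bourni. $C^{1,\alpha}$ theory for the prescribed mean curvature equation with Dirichlet data. \emph{J. Geom. Anal.} 21 (2011), 982--1035.

\bibitem[CM]{CM} D. Cioranescu, F. Murat. Un terme \'etrange venu d'ailleurs. In \emph{Nonlinear partial differential equations and their applications, Coll\`ege de France Seminar, Vol. II}, Pitman, 1982.

\bibitem[DHP]{DHP} M. Dindo\v s, S. Hofmann, J. Pipher. Regularity and Neumann problems for operators with real coefficients satisfying Carleson conditions. \emph{J. Funct. Anal.} 285 (2023), 110024.

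\bibitem[Fen]{Fen} J. Feneuil. An alternative proof of the solvability of the $L^p$-regularity problem for Dahlberg-Kenig-Pipher operators on $\R^n_+$. arXiv preprint, 2023.

\bibitem[Gar]{Gar} A. M. Garsia. \emph{Martingale inequalities: seminar notes on recent progress}. Benjamin, 1973.

\bibitem[GT]{GT} D. Gilbarg, N. S. Trudinger. \emph{Elliptic partial differential equations of second order}. Second edition, Springer, 1983.

\bibitem[Giu]{Giu} E. Giusti. Boundary behavior of non-parametric minimal surfaces. \emph{Indiana Univ. Math. J.} 22 (1972), 435--444.

\bibitem[JS]{JS} H. Jenkins, J. Serrin. The Dirichlet problem for the minimal surface equation in higher dimensions. \emph{J. Reine Angew. Math.} 229 (1968), 170--187.

\bibitem[JK]{JK} D. Jerison, C. Kenig. The Dirichlet problem in non-smooth domains. \emph{Ann. of Math.} 113 (1981), 367--382.

\bibitem[KP93]{KP93} C. Kenig, J. Pipher. The Neumann problem for elliptic equations with non-smooth coefficients. \emph{Invent. Math.} 113 (1993), 447--509.

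\bibitem[KP01]{KP01} C. Kenig, J. Pipher. The Dirichlet problem for elliptic equations with drift terms. \emph{Publ. Mat.} 45 (2001), 199--217.

\bibitem[LN]{LN} J. Lewis, K. Nystr\"om. Boundary behaviour for $p$ harmonic functions in Lipschitz and starlike Lipschitz ring domains. \emph{Ann. Sci. \'Ecole Norm. Sup.} 40 (2007), 765--813.

\bibitem[Lie]{Lie} G. Lieberman. The Dirichlet problem for quasilinear elliptic equations with continuously differentiable boundary data. \emph{Comm. Partial Differential Equations} 11 (1986), 167--229.

\bibitem[Mey]{Mey} D. Meyer. On the attainment of boundary data in variational problems with linear growth. arXiv:2510.01515.

\bibitem[MZ]{MZ} N. Meyers, W. Ziemer. Integral inequalities of Poincar\'e and Wirtinger type for BV functions. \emph{Amer. J. Math.} 99 (1977), 1345--1360.

\bibitem[MPT]{MPT} M. Mourgoglou, B. Poggi, X. Tolsa. Solvability of the Poisson-Dirichlet problem with interior data in $L^{p'}$-Carleson spaces and its applications to the $L^p$-regularity problem. arXiv:2207.10554.

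\bibitem[MT]{MT} M. Mourgoglou, X. Tolsa. The regularity problem for the Laplace equation in rough domains. \emph{Duke Math. J.} 173 (2024), 1731--1837.

\bibitem[Rei]{Rei} R. Reilly. Applications of the Hessian operator in a Riemannian manifold. \emph{Indiana Univ. Math. J.} 26 (1977), 459--472.

\bibitem[Ver]{Ver} G. Verchota. Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains. \emph{J. Funct. Anal.} 59 (1984), 572--611.

\bibitem[Wil86]{Wil86} G. H. Williams. Global regularity for solutions of the minimal surface equation with continuous boundary values. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 3 (1986), 411--429.

\bibitem[Wil87]{Wil87} G. H. Williams. The best modulus of continuity for solutions of the minimal surface equation. \emph{Pacific J. Math.} 129 (1987), 193--208.

\end{thebibliography}

\end{document}
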